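# On the dimension of lacunary curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study curves in $\mathbb R^d$ given by lacunary trigonometric series whose terms are scaled by powers of a matrix. The frequencies and phases are arbitrary, so the curves need not be self-affine. Under a spanning condition, we show that the Hausdorff and box-counting dimensions of the image and of the graph are given by the singular value function. This determines the dimension of the complex Weierstrass curve for every real base and all phases. It also proves the Kaplan–Yorke formula for a family of non-conformal attracting tori, with no genericity assumption.

## 1. Introduction

### 1.1 Motivation

The graph of the Weierstrass function $\sum\lambda^j\cos(2\pi b^jt)$, with $1/b<\lambda<1$, has Hausdorff dimension $2+\log_b\lambda$. Hunt [7] proved this for random phases. For integer $b$, it was proved by Barański, Bárány and Romanowska [2] when $\lambda$ is close to $1$, and by Shen [17] in general. Ren and Shen [15] replaced the cosine by an analytic function, and Li, Pan, Tong and Xu [11] treated finite smoothness. The recent preprint [19] covers analytic functions and all real $b>1$.

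Much less is known about the corresponding curves. The basic example is $\sum b^{-\alpha j}e^{i(b^jt+\theta_j)}$. Barański [1] studied its box-counting dimension for integer $b$ and zero phases. For integer $b$, Ren and Shen [16] determined the dimension of the graph of $\sum\lambda^j\psi(b^jt)$, where $\psi$ is analytic and vector-valued and $\lambda$ is a scalar. For random phases, dimension formulas are due to Lai, Lau and Zhang [10] and to Luo and Zhang [13].

Non-conformal curves arise when $\lambda$ is replaced by a matrix. They occur, for instance, as sections of the attracting tori of Kaplan, Mallet-Paret and Yorke [9] once the fibre has dimension at least two. The expected dimension is then the Lyapunov dimension. Li, Pan and Zhang [12] recently confirmed the analogous prediction for Zariski dense affine systems, but these curves do not come from affine systems.

The problem is whether the predicted formulas hold for every individual curve. Our first result (Theorem 1) shows that they do, for both image and graph, in all dimensions and for arbitrary lacunary frequencies and phases. To our knowledge, for $d\ge2$ no such theorem was available for non-integer bases or for non-scalar matrices. Our second result (Theorem 2) treats the matrix Weierstrass series and the attracting tori. We consider trigonometric terms only, so the results on analytic $\psi$ in [16, 19] are not contained in ours.

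Our argument has some resemblance to the treatment of abraded polyhedra by Bárány, Domokos and Szesztay [3]. Their fractal changes from one generation to the next. They replace self-affinity by local charts which obey uniform estimates. They then find a projection under which the pieces are separated and retain their leading singular values. Local charts and a separating projection also appear in our proof. In [3], the separating projection comes from the positivity of certain inverse matrices. Here we construct it for a larger curve, made of several translates of the original one. We then show that, if the dimension formula fails, the extra translates carry almost no new information.

The last step builds on Wu's idea [18] of comparing two nearby projections which both have small entropy; see also [11, 12]. Its proof adapts Hochman's use [5] of the Kaimanovich–Vershik inequality [8] and of saturation along subspaces. The passage from entropy to dimension is a form of the local entropy averages of Hochman and Shmerkin [6]. Differences of translates of a Weierstrass function were studied in [15].

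Section 2 introduces the curves and their charts and states the results. Section 3 proves a uniform entropy estimate. Theorem 1 is deduced in Section 4, and Theorem 2 in Section 5.

## 2. The curves, their local charts, and the dimension

### 2.1 Lacunary curves

Logarithms are to base $2$. Throughout, $b_0\ge1$ and $b_{j+1}/b_j\ge q>1$. We write $n_j=\lfloor\log b_j\rfloor$ and
$$F(t)=\sum_{j\ge0}\operatorname{Re}\big(c_je^{ib_jt}\big),\qquad c_j\in\mathbb C^d .$$

**Definition 1.** Let $\Lambda$ be a real $d\times d$ matrix whose eigenvalues have real parts $0<\alpha_1\le\dots\le\alpha_d<1$. We call $F$ a *$\Lambda$-curve* if $c_j=b_j^{-\Lambda}u_j$ with $(u_j)$ bounded, and the following *spanning condition* holds for some $K$. For every $r\ge1$ and every unit vector $e\in\mathbb R^d$, there is a $j$ with
$$r\le b_j\le Kr\quad\text{and}\quad|\langle e,(r/b_j)^\Lambda u_j\rangle|\ge1/K .$$

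Some condition of this kind is necessary, since otherwise the curve could lie in a hyperplane.

### 2.2 Local charts

The proof uses projections along arbitrary lines, so we need a larger class of curves.

**Definition 2.** Fix $K\ge1$ and $0<\alpha\le\beta<1$. A *regular curve* is a curve $F$ together with Euclidean norms $\|\cdot\|_n$, $n\ge0$, on $\mathbb R^d$ (extended to $\mathbb C^d$) such that:

- **(R1)** $K^{-1}2^{\alpha k}\|x\|_n\le\|x\|_{n+k}\le K2^{\beta k}\|x\|_n$ for all $n,k\ge0$;
- **(R2)** $\|c_j\|_{n_j}\le K$ for all $j$;
- **(R3)** for every $n$ and every real functional $e$ of norm one with respect to $\|\cdot\|_n$, there is a $j$ with $n\le n_j\le n+K$ and $|e(c_j)|\ge1/K$.

A $\Lambda$-curve is regular for $\|x\|_n=|2^{n\Lambda}x|$, with any $0<\alpha<\alpha_1$ and $\alpha_d<\beta<1$. The image of a regular curve under a linear surjection is regular for the quotient norms, with the same constants.

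A *local chart* of level $n$ is a linear isometry $B_n$ from standard $\mathbb R^d$ onto $(\mathbb R^d,\|\cdot\|_n)$. The images of the unit lattice cubes are the *cells* of level $n$, and $[x]_n$ is the cell containing $x$. Put $V(n)=-\log|\det B_n|$. An *$n$-interval* is any interval of length $2^{-n}$. The letter $C$ denotes constants depending only on $d,q,K,\alpha,\beta$.

**Lemma 1.** *Let $\kappa=\min\{\alpha,1-\beta\}$, and let $(\zeta_j)$ be a bounded complex sequence. On a $k$-interval, the oscillation of $\sum\operatorname{Re}(\zeta_jc_je^{ib_jt})$ in the norm $\|\cdot\|_k$ is at most*
$$C\sum_j|\zeta_j|\,\|c_j\|_{n_j}2^{-\kappa|k-n_j|}.$$
*In particular, the oscillation of $F$ is at most $C$.*

*Proof.* The $j$th term oscillates by at most $|\zeta_j|\|c_j\|_k\min\{2,b_j2^{-k}\}$. Apply (R1), and note that each level contains at most $C$ of the $n_j$. ∎

### 2.3 The dimension

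Set $\alpha_{d+1}=1$. Let $k\le d$ be the largest index with $\alpha_1+\dots+\alpha_k<1$, and define
$$s_0=k+\frac{1-\alpha_1-\dots-\alpha_k}{\alpha_{k+1}}. \tag{1}$$
In terms of Falconer's singular value function $\varphi^s$ [4], this is the infimum of those $s$ for which $\sum_n2^n\varphi^s(2^{-n\Lambda}\oplus2^{-n})<\infty$.

**Theorem 1.** *Let $F$ be a $\Lambda$-curve, and let $E\subset\mathbb R$ be a bounded Borel set of positive Lebesgue measure. Then*
$$\dim_H\operatorname{graph}(F|_E)=\dim_B\operatorname{graph}(F|_E)=s_0,$$
$$\dim_HF(E)=\dim_BF(E)=\min\{d,s_0\}.$$

Taking $\Lambda=\alpha\,\mathrm{Id}$ and $u_j=b_j^\alpha a_j(1,-i)$ gives the following.

**Corollary 1.** *Let $0<\alpha<1$, $1<q\le b_{j+1}/b_j\le Q$ and $|a_j|\asymp b_j^{-\alpha}$. Over every interval of positive length, the image of $\sum a_je^{ib_jt}$ has Hausdorff dimension $\min\{2,1/\alpha\}$, and its graph has Hausdorff dimension $\min\{1/\alpha,3-2\alpha\}$.*

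### 2.4 Constant scaling

Let $b>1$, and let $A$ be a real $d\times d$ matrix whose eigenvalues have moduli in $(1/b,1)$. For an $A$-invariant subspace $U$, define $s_0(U)$ by (1), using the exponents $-\log_b|\lambda|$ of the eigenvalues $\lambda$ of $A|_U$. For an $\mathbb R^d$-valued function $\Psi$, let $U(\Psi)$ be the common kernel of the functionals $e$ for which $e\circ\Psi$ is Lipschitz.

**Theorem 2.** *In both of the following cases, $U=U(\Psi)$ is $A$-invariant.*

*(i) Let $\psi:\mathbb R\to\mathbb R^d$ be a trigonometric polynomial and $\Psi(t)=\sum_{j\ge0}A^j\psi(b^jt)$. Over every bounded interval of positive length, the graph of $\Psi$ has Hausdorff and box-counting dimension $s_0(U)$. If $U=\mathbb R^d$, the image has dimension $\min\{d,s_0(U)\}$.*

*(ii) Let $M$ be a hyperbolic automorphism of $\mathbb T^2$ with spectral radius $b$, and let $\psi:\mathbb T^2\to\mathbb R^d$ be a trigonometric polynomial. The attractor of $(x,y)\mapsto(Mx,Ay+\psi(x))$, which is the graph of $\Psi(x)=\sum_{j\ge0}A^j\psi(M^{-j-1}x)$, has Hausdorff and box-counting dimension $1+s_0(U)$.*

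When $U=\mathbb R^d$, the number in (ii) is the Kaplan–Yorke dimension of the map.

## 3. The entropy of regular curves

A *gauge* for a regular curve is a real sequence $\omega$ such that
$$\omega(n')-\omega(n)\le\min\{n'-n,\ V(n')-V(n)\}+K\qquad(n\le n').$$
Write $H_J$ for entropy when $t$ is uniform on $J$. For an $n$-interval $J$, put
$$\operatorname{def}(J,m)=\omega(n+m)-\omega(n)-H_J([F]_{n+m}).$$
Let $\Delta_m$ be the supremum of $\operatorname{def}(J,m)$ over all regular curves with the given $d,q,K,\alpha,\beta$, all gauges, all $n$ and all $J$.

**Proposition 1.** $\limsup_{m\to\infty}\Delta_m/m\le0$.

We use induction on $d$. For $d=0$ we have $V=0$ and $\Delta_m\le K$. Let $d\ge1$, and assume the proposition in dimension $d-1$, for all values of the constants.

Divide an $n$-interval $J$ into $(n+m)$-intervals $J'$. The entropy of $[F]_{n+m}$ is at most $C$ given $J'$, and also given $[F]_{n+m+m'}$. The chain rule therefore yields
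$$\operatorname{def}(J,m+m')\le\operatorname{def}(J,m)+\operatorname*{avg}_{J'}\operatorname{def}(J',m')+C. \tag{2}$$
Thus $\Delta_m+C$ is subadditive, the limit $\delta=\lim\Delta_m/m\le1$ exists, and $\Delta_m\ge\delta m-C$. **For the rest of this section we suppose that $\delta>0$**, and we derive a contradiction.

### 3.1 Entropy and noise

We write $I$ for mutual information, $h$ for differential entropy, and $\operatorname{TV}\le1$ for total variation distance. By Fano's inequality, two laws carried by $N$ cells and at distance $\theta$ have entropies differing by at most $\theta\log N+1$.

Let $Z_n$ be the image under $B_n$ of a standard Gaussian vector. All such noise vectors are independent of one another and of everything else.

**Lemma 2.** *Let $X$ be a bounded random vector and $x_0\in\mathbb R^d$. Let $S$ be a finite set of levels with largest element $n$, and put $I_S=I(X;(X+Z_r)_{r\in S})$. Then*
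$$H([X]_n)\le C\,\mathbb E\log(2+\|X-x_0\|_n),$$
$$I_S\le C\,\mathbb E\|X-x_0\|_n^2,\qquad |I_S-H([X]_n)|\le C.$$

*Proof.* For the first bound, apply Gibbs' inequality with weights proportional to $(1+\text{distance from }x_0)^{-d-1}$. For the second, compare with the Gaussians centred at $x_0$, and use $\sum_{r\le n}\|x\|_r^2\le C\|x\|_n^2$. The second bound, conditioned on $[X]_n$, gives $I_S\le H([X]_n)+C$. The first, conditioned on $X+Z_n$, gives $H([X]_n\mid X+Z_n)\le C$, and hence the reverse inequality. ∎

Let $m$ be so large that $\|\cdot\|_{k-m}\le\|\cdot\|_k$ for all $k\ge m$. If $X$ has law $\mu$, put
$$\mathcal W_k(\mu)=I(X;X+Z_k)-I(X;X+Z_{k-m}).$$
In law, $Z_{k-m}$ is the sum of $Z_k$ and an independent Gaussian. Hence data processing shows that $\mathcal W_k$ is concave in $\mu$. We write $H_k(\mu)=H([X]_k)$.

The next lemma says that near invariance under one translation forces almost full entropy in that direction.

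**Lemma 3.** *Let $\mu=\mathbb E\mu_R$ be a compactly supported mixture of laws whose supports have $\|\cdot\|_{k-m}$-diameter at most $C$. Then*
$$\mathcal W_k(\mu)\ge\mathbb EH_k(\mu_R)-C. \tag{3}$$
*Let $0<\|v\|_{k-m}\le1$ and $N=\lceil\|v\|_{k-m}^{-2}\rceil$. Let $\pi$ be the quotient map by $\mathbb Rv$, and let $\theta$ be the total variation distance between $X+Z_k$ and $X+Z_k+v$. Then*
$$\mathcal W_k(\mu)\ge\mathbb EH_k(\pi\mu_R)+\log\frac{\|v\|_k}{\|v\|_{k-m}}-\log(1+\|v\|_k)-N\theta-C. \tag{4}$$

*Proof.* Inequality (3) follows from concavity and Lemma 2.

Let $S=(\epsilon_1+\dots+\epsilon_N)v$, where the $\epsilon_i$ are independent fair bits. We have
$$h(X+Z_k+\epsilon_1v)-h(X+Z_k)=I(\epsilon_1;X+Z_k+\epsilon_1v)\le\theta .$$
By data processing, each further bit adds at most $\theta$; this is the Kaimanovich–Vershik inequality. Adding $S$ cannot decrease $h(X+Z_{k-m})$. Therefore
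$$\mathcal W_k(\mu)\ge\mathcal W_k(\operatorname{law}(X+S))-N\theta .$$

By concavity, it remains to bound $\mathcal W_k(\operatorname{law}(X+S))$ from below when $X$ has law $\mu_R$. The term of level $k-m$ is at most $C$, because $\mathbb E\|S-\mathbb ES\|_{k-m}^2\le1$.

In the chart $B_k$, split all vectors into components parallel and perpendicular to $v$. Then
$$h(X+S+Z_k)\ge h(X^\perp+Z_k^\perp)+h(S+Z_k^\parallel).$$
Binomial probabilities are at most $C/\sqrt N$. So the density of $S+Z_k^\parallel$ is at most $C(1+\|v\|_k)/(\sqrt N\|v\|_k)$. Together with Lemma 2 in the quotient, this gives (4). ∎

### 3.2 Nearby translates

**Lemma 4.** *For every $\varepsilon>0$ there is an arbitrarily small $\eta>0$ such that the following holds for all large $L$. Let $t$ be uniform on an $n^*$-interval $J$, and put $X=F(t+\tau)$, $X'=F(t+\tau')$ and $Y=X'-X$. Suppose that:*

*(a) $\operatorname{def}(J+\tau,L)$ and $\operatorname{def}(J+\tau',L)$ are at least $(\delta-\eta)L$;*

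*(b) for $\eta L\le k\le(1-\eta)L$, the oscillation of $Y$ on each $(n^*+k)$-interval is at most $\eta$ in the norm $\|\cdot\|_{n^*+k}$.*

*Then $H([Y]_{n^*+L}\mid[X]_{n^*+L})\le\varepsilon L$.*

*Proof.* We count levels from $n^*$, and "dyadic" refers to the subdivision of $J$. We choose integers $a,m,p,l$, then $1/\eta$, then $L$, each large in terms of its predecessors. With a second independent family of noise vectors $\widetilde Z_r$, define
$$O_r=X+Z_r,\qquad O'_r=X'+Z_r,\qquad T_r=Y+\widetilde Z_r\qquad(0\le r\le L).$$

For a level $k$, let $n=l\lfloor k/l\rfloor$, and let $P=P(k)$ be the dyadic $n$-interval containing $t$. Call $k$ *inner* if $k\ge n+p$, $n\ge\eta L$ and $k\le(1-\eta)L$. The proportion of other levels is at most $p/l+2\eta+O(l/L)$.

Call a nonnegative quantity *negligible* if its expectation, averaged over inner $k$, can be made arbitrarily small by the choice of $p,l,\eta,L$, with $a,m$ fixed. Let $y_P$ be the value of $Y$ at the left endpoint of $P$. By (b), $\|Y-y_P\|_{k+a}\le K2^{l+a}\eta$ for inner $k$.

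*Step 1: fine observations say little about $P$.* The chain rule gives
$$I(t;O_r\mid O_{<r})=I(P(r);O_r\mid O_{<r})+I(t;O_r\mid O_{<r},P(r)).$$
Sum this over the complete blocks $n\le r<n+l$ in $[0,L]$. By (a) and Lemma 2, the left sides add up to at most $\omega(L)-\omega(0)-(\delta-\eta)L+C$. Within one block, the last terms add up to
$$I(t;O_{<n+l}\mid P)-I(t;O_{<n}\mid P)\ge\omega(n+l)-\omega(n)-\Delta_l-C.$$
Consequently
$$\sum_rI(P(r);O_r\mid O_{<r})\le\Big(\frac{\Delta_l+C}{l}-\delta+\eta\Big)L+O(l).$$
Adding $p$ consecutive terms shows that $I(P;O_k\mid O_{\le k-p})$ is negligible.

By Lemma 2, $I(t;T_{\le k}\mid P)$ is negligible too. Put $\rho=(O_{\le k-p},T_{\le k})$. Then
$$I(P;O_k\mid\rho)\le I(P;O_k\mid O_{\le k-p})+I(t;T_{\le k}\mid P)$$
is negligible. The same argument shows that $I(P;O'_k\mid O'_{\le k-p},T_{\le k})$ is negligible.

*Step 2: near invariance.* Write
$$\operatorname{dep}(U;P\mid\rho)=\mathbb E\operatorname{TV}\big(\operatorname{law}(U\mid P,\rho),\operatorname{law}(U\mid\rho)\big).$$
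By Pinsker's inequality, this is at most $I(U;P\mid\rho)^{1/2}$. If the joint law of the three variables moves by $\theta$ in total variation, it changes by at most $4\theta$.

Compare the two random vectors
$$\big(O'_k,\ P,\ (O'_r)_{r\le k-p},\ T_{\le k}\big)\quad\text{and}\quad\big(O_k+y_P,\ P,\ (O_r+T_k)_{r\le k-p},\ T_{\le k}\big).$$
Given $t$ and the $\widetilde Z_r$, the second is obtained from the first by shifting $Z_k$ by $y_P-Y$, and each $Z_r$ with $r\le k-p$ by $\widetilde Z_k$. Their distance is therefore at most $C(2^{-\alpha p}+2^l\eta)$. The last two entries of the second vector generate the same $\sigma$-algebra as $\rho$. By Step 1, both
$$\operatorname{dep}(O_k;P\mid\rho)\quad\text{and}\quad\operatorname{dep}(O_k+y_P;P\mid\rho)$$
are negligible.

Let $\mu_\rho$ be the law of $X$ given $\rho$. The law of $O_k$ given $\rho$ is $\nu_\rho=\mu_\rho*\operatorname{law}(Z_k)$. We have just shown that the translate $\nu_\rho+y_P$ is, up to a negligible error, a law depending only on $\rho$.

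Take copies $t_1,t_2$ of $t$ which are independent given $\rho$. Let $P_1,P_2$ be their intervals, and put $v=y_{P_1}-y_{P_2}$. The triangle inequality shows that
$$\theta=\operatorname{TV}(\nu_\rho,\nu_\rho+v)\quad\text{is negligible.} \tag{5}$$
Comparing each $Y(t_i)$ with $T_k$ also gives $\mathbb E\|v\|_k^2\le C$.

*Step 3: $v$ is usually small.* Let $\mathcal B_k$ be the event that $\|v\|_{k+a}\ge1$ and $\|v\|_k\le a$. Let $R$ be the dyadic $(k-m)$-interval containing $t$. Denote by $\mu_R$ and $\mu_{R,\rho}$ the corresponding conditional laws of $X$.

Lemmas 1 and 2 give $I(t;\rho\mid R)\le C(4^{-\alpha(p-m)}+4^l\eta^2)$. Hence
$$\chi=\mathbb E\big[\operatorname{TV}(\mu_{R,\rho},\mu_R)\mid\rho\big]$$
is negligible. Both laws are carried by $2^{Cm}$ cells of level $k$. With $\Omega_k=\omega(k)-\omega(k-m)$, inequality (3) gives
$$\mathcal W_k(\mu_\rho)\ge\Omega_k-\Delta_m-Cm\chi-C. \tag{6}$$

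On $\mathcal B_k$ we can improve this. The curve $\pi F$, obtained by taking the quotient by $\mathbb Rv$, is regular. Its volume sequence is $V(n)-\log\|v\|_n$, up to an additive constant. By (R1), $\omega(n)-\log\|v\|_n$ is a gauge for it, with $2K$ in place of $K$. The induction hypothesis gives
$$H_k(\pi\mu_R)\ge\Omega_k-\log\frac{\|v\|_k}{\|v\|_{k-m}}-o(m),$$
uniformly in $v$ and $R$. On $\mathcal B_k$ we also have $\|v\|_{k-m}\le1$ and $N\le C4^{m+a}$. So (4) yields
$$\mathcal W_k(\mu_\rho)\ge\Omega_k-o(m)-Cm\chi-C4^{m+a}\theta\qquad\text{on }\mathcal B_k. \tag{7}$$
Here $o(m)$ refers to $m\to\infty$ with $a$ fixed.

Let $\mu$ be the law of $X$. Concavity, (6) and (7) give, for inner $k$,
$$\mathcal W_k(\mu)\ge\Omega_k-\delta m+\delta m\,\mathbb P(\mathcal B_k)-o(m)-Cm\,\mathbb E\chi-C4^{m+a}\,\mathbb E\theta .$$
For the other $k\ge m$, (3) gives $\mathcal W_k(\mu)\ge\Omega_k-\delta m-o(m)$. On the other hand, telescoping, (a) and the gauge inequality give
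$$\sum_{k=m}^L(\mathcal W_k(\mu)-\Omega_k)\le-m(\delta-\eta)L+O(m^2).$$
Since $\delta>0$ and $\chi,\theta$ are negligible, the average of $\mathbb P(\mathcal B_k)$ over inner $k$ can be made at most $1/a$. By Chebyshev's inequality, the average of $\mathbb P(\|v\|_{k+a}\ge1)$ is then at most $C/a$.

*Step 4: summation.* Put
$$i_k=I(t;T_{k+1},\dots,T_{k+a}\mid T_{\le k},O_{\le L}).$$
Dropping observations from the conditioning can only increase $i_k$, because observations are independent given $t$. In particular, Lemma 2 gives $i_k\le Ca$ for all $k$.

For inner $k$, keep only $\rho$ and apply Lemma 2 with $x_0=Y(t_2)$. This gives
$$i_k\le C\,\mathbb E\log\big(2+\|Y(t_1)-Y(t_2)\|_{k+a}\big)\le C+Ca\,\mathbb P(\|v\|_{k+a}\ge1).$$
Hence $\sum_{k\le L-a}i_k\le CL$. By the chain rule, $I(t;T_{\le L}\mid O_{\le L})\le CL/a+O(a)$.

By Lemma 2, applied to $X$ and to $(X,Y)$, the left side differs from $H([Y]_L\mid[X]_L)$ by at most $C$. Taking $a$ large completes the proof. ∎

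### 3.3 Almost periods

We next find many translations which nearly agree at high frequencies and are linearly independent at lower ones.

**Lemma 5.** *Given $1<q\le Q$, an integer $D$ and $\eta>0$, there are $c,\sigma>0$ and an integer $g$ with the following property. Let $N$ be large, and let $0<b_0<\dots<b_N$ have consecutive ratios in $[q,Q]$. Then there are a block $B\subset[0,(1-c)N]$ of $g$ consecutive indices and points $\tau_1,\dots,\tau_D\in[0,1/b_0]$ such that*
$$|e^{ib_j\tau_\nu}-e^{ib_j\tau_1}|\le\eta\qquad(\max B<j\le N,\ 1\le\nu\le D),$$
$$\max_{j\in B}\Big|\sum_\nu w_\nu e^{ib_j\tau_\nu}\Big|\ge\sigma|w|\qquad(w\in\mathbb R^D).$$

*Proof.* Divide the circle into $R\ge\max\{2Q,2\pi/\eta\}$ equal arcs. Let $t$ be uniform on $[0,1/b_0]$, and let $\xi_j$ be the arc containing $e^{ib_jt}$.

If $|t-t'|\le\pi/b_j$ and $\xi_j(t)=\xi_j(t')$, then $|t-t'|\le\pi/(Qb_j)$. By induction, $(\xi_0,\dots,\xi_N)$ determines $t$ up to $\pi/b_N$. Its entropy is therefore at least $N\log q-2$.

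Put $c=\log q/(4\log R)$. The last $cN+g+1$ variables contribute at most $\frac14N\log q+O(1)$. Dividing the others into blocks and using the chain rule, we find a block $B$ with
$$H(\xi_B\mid\xi_{>B})\ge\tfrac12g\log q. \tag{8}$$

Let $z(t)=(e^{ib_jt})_{j\in B}\in\mathbb R^{2g}$, and let $\sigma_0>0$ be small. Suppose that, on each atom of $\xi_{>B}$, all values of $z$ lie within $\sigma_0$ of a subspace of dimension less than $D$. These values can then be partitioned into at most $(10\sqrt g/\sigma_0)^D$ sets of diameter at most $4\sigma_0$.

Knowing the atom and the set determines $\xi_j$, unless $e^{ib_jt}$ is within $4\sigma_0$ of an endpoint of an arc. This exception has probability $O(R\sigma_0)$, because the phase has bounded density. Choose $\sigma_0$, depending only on $q$ and $R$, so small that Fano's inequality gives
$$H(\xi_B\mid\xi_{>B})\le D\log(10\sqrt g/\sigma_0)+\tfrac14g\log q .$$
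For large $g$ this contradicts (8).

Thus some atom contains points $\tau_1,\dots,\tau_D$ such that each $z(\tau_\nu)$ is at distance more than $\sigma_0$ from the span of its predecessors. These vectors have length $\sqrt g$ and Gram determinant at least $\sigma_0^{2D}$. Both assertions follow. ∎

### 3.4 Determinants and separation

Independent translates have a larger joint entropy than the extremal value. We prove this by following a determinant through the levels. It produces projections which separate the subintervals of many pieces.

**Lemma 6.** *There are $c>0$, an integer $D$ and $\Theta>0$ with the following property. Let $J$ be an $n^*$-interval, $\tau_1,\dots,\tau_D\in\mathbb R$, $\Gamma\ge1$ and $\lambda_j=2^{-n^*}b_j$. Suppose that for each unit vector $w\in\mathbb R^D$ there is a $j$ with*
$$\lambda_j\le\Gamma\quad\text{and}\quad\lambda_j\|c_j\|_{n^*}\Big|\sum_\nu w_\nu e^{ib_j\tau_\nu}\Big|\ge\Theta. \tag{9}$$
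*Then $\mathbf X=([F(t+\tau_\nu)]_{n^*+L})_{\nu\le D}$ satisfies*
$$H_J(\mathbf X)\ge\omega(n^*+L)-\omega(n^*)-(\delta-c)L-O_\Gamma(1).$$

*Proof.* Rescale and translate time so that $J=[0,1]$, count levels from $n^*$, and use the coordinates of the chart $B_{n^*}$. The frequencies are now the $\lambda_j$. We have $|c_j|\le C\lambda_j^{-\alpha}$ if $\lambda_j\ge1$, and $|c_j|\le C\lambda_j^{-\beta}$ otherwise. Put $\gamma=\alpha/4$. We choose $m$, $m'$, $D$ and $\Theta$ large, in this order.

*Step 1: maximal minors.* Fix $j$ and one of the $d$ coordinates. The corresponding entries of $c_je^{i\lambda_j\tau_\nu}$, $\nu\le D$, form a vector in $\mathbb C^D$. We call its real and imaginary parts *columns of frequency $\lambda_j$*.

At level $n$, multiply each column of frequency $\lambda$ by
$$W_n(\lambda)=(\lambda2^{-n})^\gamma\min\{1,\lambda2^{-n}\}.$$
Add $D$ further columns, namely the standard basis vectors multiplied by $D2^{-\alpha L}$. Let $\Pi(n)$ be the largest absolute determinant of $D$ of these columns. It is attained, because the weighted columns tend to zero as $j\to\infty$. Call the members of one maximizing family the *pivots* at level $n$.

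By (9) and the Cauchy–Binet formula, $\log\Pi(0)\ge-O_\Gamma(1)$. For $L'=m\lfloor L/m\rfloor$, every column at level $L'$ has length at most $CD2^{-\alpha L'}$. Hence $\log\Pi(L')\le-\alpha DL+O(1)$.

Let $k(n)$ be the number of pivots at level $n$ which have frequency at most $2^{n+m}$. Using the same columns at level $n+m$ shows that
$$\log\Pi(n)-\log\Pi(n+m)\le m(\gamma D+k(n)).$$
Call $n\in\{0,m,\dots,L'-m\}$ *rich* if $k(n)\ge\alpha D/4$. Summing over $n$ and using $k(n)\le D$, we obtain
$$\#\{\text{rich }n\}\ge\frac{\alpha L}{2m}-O_\Gamma(1). \tag{10}$$

*Step 2: a projection.* Each dyadic range of frequencies contains at most $C$ columns. If $D$ is large, every rich $n$ therefore has a pivot of frequency $\lambda\le2^{n-m'}$.

Let $w\in\mathbb R^D$ have scalar product $1$ with this weighted pivot and $0$ with the other pivots. By Cramer's rule and maximality, its scalar product with every column at level $n$ has modulus at most $1$. In particular, $\sum|w_\nu|\le2^{\alpha L}$.

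Let $\lambda_*\ge1$ be a constant, depending only on $q$ and $\alpha$, to be fixed in Step 3. We claim that $\lambda\ge\lambda_*$ whenever $2^n\ge\max\{\Gamma,\lambda_*\}$. Indeed, an unweighted column $u$ of frequency $\lambda<\lambda_*$ satisfies
$$\lambda^{1+\gamma}|\langle u,w\rangle|\le C\sqrt D\lambda_*^2|w|.$$
For large $\Theta$, the frequency supplied by (9) is at least $1$. One of its columns then has the corresponding quantity at least $\Theta|w|/\sqrt{2d}$. At level $n$ both quantities are multiplied by the same factor, so this contradicts the choice of $w$. We discard the $O_\Gamma(1)$ rich levels to which the claim does not apply.

Let $f$ be the coordinate of $\sum_\nu w_\nu F(t+\tau_\nu)$ to which the pivot belongs. Its amplitude at $\lambda_j$ is at most $\sqrt2/W_n(\lambda_j)$, and its amplitude at $\lambda$ is at least $1/W_n(\lambda)$. Write $f=f_1+f_2$, where $f_1$ contains the frequencies up to $2^n$. Summing geometric series, with $G=2^{(1+\gamma)n}$, gives
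$$|f_2|\le C,\qquad|f_1'(t)-f_1'(t')|\le CG|t-t'|^\gamma. \tag{11}$$
Moreover, $\mathbf X$ determines $f$ up to an error $C$, by (R1) and the bound on $\sum|w_\nu|$.

*Step 3: separation.* Choose a Schwartz function $\phi$ such that $\int\phi(x)e^{i\xi x}dx$ equals $1$ at $\xi=1$ and vanishes outside $(1/q,q)$. By lacunarity, for every $t_0$,
$$\Big|\int\big(f_1'(t_0+x/\lambda)-f_1'(t_0)\big)\phi(x)\,dx\Big|\ge\tfrac12G\lambda^{-\gamma}.$$
By (11), the range $|x|>x_*$ contributes at most half of this lower bound, for some $x_*=x_*(q,\alpha)\ge1$.

Using (11) once more, we find $c_1=c_1(q,\alpha)>0$ such that every interval of length $4x_*/\lambda$ contains an interval of length $c_1/\lambda$ on which $|f_1'|\ge c_1G\lambda^{-\gamma}$. Set $\lambda_*=4x_*$. A proportion at least $c_0=c_0(q,\alpha)>0$ of the dyadic $n$-intervals $P\subset[0,1]$ then satisfy
$$2^{-n}|f_1'|\ge c_1(2^n/\lambda)^\gamma\ge c_12^{\gamma m'}\quad\text{on }P.$$
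Call these intervals *steep*. If $m'$ is large in terms of $m$, two points of a steep interval with the same value of $\mathbf X$ are at distance at most $2^{-n-m}$.

Let $\mathcal Q_n$ be the dyadic partition of level $n$. For $t$ uniform on a steep interval $P$, we get
$$I_P(\mathcal Q_{n+m};\mathbf X)\ge m-1\ge\omega(n+m)-\omega(n)-C.$$
On every $n$-interval $P$ with $n+m\le L$, the first translate alone gives
$$I_P(\mathcal Q_{n+m};\mathbf X)\ge H_P([F(t+\tau_1)]_{n+m})-C\ge\omega(n+m)-\omega(n)-\Delta_m-C.$$
The chain rule and (10) now yield
$$H(\mathbf X)\ge\omega(L)-\omega(0)-\frac{\Delta_m+C}{m}L+\frac{c_0\alpha\Delta_m}{2m}L-O_\Gamma(1).$$
For large $m$, this proves the lemma with $c=c_0\alpha\delta/4$. ∎

### 3.5 The entropy estimate

*Proof of Proposition 1.* Take $c,D,\Theta$ from Lemma 6. Take $\eta\le c/4$ from Lemma 4, applied with $\varepsilon=c/(4D)$. Let $\eta_1\le K^{-2}$ be sufficiently small in terms of $\eta$.

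For large $M$, choose a regular curve, a gauge and an $n^\circ$-interval $J_0$ with $\operatorname{def}(J_0,M)\ge\delta M-C$. Call $j$ *significant* if
$$\|c_j\|_{n_j}\ge\eta_1\quad\text{and}\quad n^\circ+\log M\le n_j\le n^\circ+M .$$
By (R3), consecutive significant frequencies have ratios in $[q,2^{K+2}]$, and their number is comparable to $M$. Apply Lemma 5 to them, with $\eta_1$ in place of $\eta$. We obtain a block $B$, a constant $\sigma$, and translations with $|\tau_\nu|\le|J_0|/M$.

Choose an integer $r$, independent of $M$, such that $\sigma\eta_1K^{-1}2^{(1-\beta)r}\ge\Theta$. Put
$$n^*=\min_{j\in B}n_j-r,\qquad L=n^\circ+M-n^* .$$
For large $M$ we have $n^*\ge n^\circ$. By the position of $B$, we have $L\ge c'M$, with $c'>0$ independent of $M$.

By (R1), condition (9) holds with a $\Gamma$ independent of $M$. By Lemma 1, condition (b) of Lemma 4 holds for each pair $\tau_1,\tau_\nu$ when $M$ is large. Indeed, every $j$ with $n^*+\log\Gamma<n_j\le n^*+L$ satisfies
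$$\|c_j\|_{n_j}\,|e^{ib_j\tau_\nu}-e^{ib_j\tau_1}|\le(K+2)\eta_1,$$
and the remaining terms contribute $O_\Gamma(2^{-\kappa\eta L})$.

The uniform measures on $J_0$ and $J_0+\tau_\nu$ are at distance at most $1/M$. Their images are carried by $2^{CM}$ cells of level $n^\circ+M$. Hence $\operatorname{def}(J_0+\tau_\nu,M)\ge\delta M-C$.

Divide $J_0$ into $n^*$-intervals $J$. By (2),
$$\operatorname*{avg}_J\operatorname{def}(J+\tau_\nu,L)\ge\delta M-\Delta_{M-L}-C\ge\delta L-o(M).$$
Each term of the average is at most $\Delta_L\le\delta L+o(M)$. So there is one $J$ with $\operatorname{def}(J+\tau_\nu,L)\ge\delta L-o(M)$ for all $\nu\le D$. As $L\ge c'M$, condition (a) of Lemma 4 holds too.

Applying Lemma 4 to the $D-1$ differences gives
$$H_J(\mathbf X)\le\omega(n^*+L)-\omega(n^*)-(\delta-\eta)L+D\varepsilon L+CD .$$
Since $\eta+D\varepsilon\le c/2$, this contradicts Lemma 6 for large $M$. Thus $\delta\le0$. ∎

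## 4. The dimension of the image and the graph

Let $F$ be a $\Lambda$-curve, with the charts $B_n=2^{-n\Lambda}$. Their singular values are $2^{-\alpha_in+o(n)}$, and $V(n)=n\operatorname{tr}\Lambda$. With $k$ as in (1), put $a=\alpha_{k+1}$. Then
$$as_0=1+\sum_{\alpha_i<a}(a-\alpha_i). \tag{12}$$

### 4.1 Upper bound

**Lemma 7.** *Over a bounded interval, the graph and the image of $F$ have upper box-counting dimension at most $s_0$.*

*Proof.* By Lemma 1, the image of an $n$-interval lies in an ellipsoid with semi-axes $2^{-\alpha_in+o(n)}$. Since $2^{-n}\le2^{-an}$, the graph over that interval can be covered by $2^{o(n)}\prod_{\alpha_i<a}2^{(a-\alpha_i)n}$ balls of radius $2^{-an}$. There are $O(2^n)$ intervals, so (12) gives the claim. ∎

### 4.2 Lower bound

**Lemma 8.** *Let $\sigma=\min\{1,\operatorname{tr}\Lambda\}$ and $\varepsilon>0$. Up to a null set, $\mathbb R$ is an increasing union of Borel sets $G$ with the following property. Let $n\le n'$, let $P$ be a dyadic $n$-interval, and let $y\in\mathbb R^d$. The dyadic $n'$-intervals in $P$ which meet $G$ and contain a point with $\|F(t)-y\|_{n'}\le1$ have total length at most*
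$$C_G\,2^{-n-\sigma(n'-n)+4\varepsilon n'} .$$

*Proof.* We may assume $\varepsilon<\sigma$. Take a large $m\ge1/\varepsilon$. The *children* of a dyadic $r$-interval $P$ are its dyadic $(r+m)$-subintervals. Two children are *neighbours* if their images are at $\|\cdot\|_{r+m}$-distance at most $2K$. A child is *crowded* if more than a proportion $2^{-(\sigma-\varepsilon)m}$ of the children are its neighbours.

Choose a maximal family of crowded children with disjoint sets of neighbours. It has at most $2^{(\sigma-\varepsilon)m}$ members. Hence the images of all crowded children lie in $C2^{(\sigma-\varepsilon)m}$ cells of level $r+m$.

The whole of $F(P)$ lies in $C2^{\sigma m}$ cells, as one sees by counting children or by comparing volumes. If a proportion $\theta$ of the children is crowded, then
$$H_P([F]_{r+m})\le\sigma m-\theta\varepsilon m+C.$$
Proposition 1, with $\omega(n)=\sigma n$, gives $\theta\le\varepsilon$ for every $P$, provided $m$ is large.

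Follow the dyadic intervals of levels $m,2m,\dots$ containing $t$. Let $G$ be the set of $t$ for which, for every $N$, at most $2\varepsilon N+N_0$ of the first $N$ intervals are crowded. By the strong law for bounded martingale differences, these sets exhaust almost all of $\mathbb R$ as $N_0\to\infty$.

If $\|F(t)-y\|_{n'}\le1$, then $\|F(t)-y\|_r\le K$ for all $r\le n'$. Among the children of a given interval, those whose images come this close to $y$ are mutual neighbours. The uncrowded ones among them thus form a proportion at most $2^{-(\sigma-\varepsilon)m}$.

Round $n$ and $n'$ to multiples of $m$, which affects only $C_G$. There are at most $2^{n'/m}$ patterns of crowded steps. Summing over them, the total length is at most
$$C_G\,2^{-n}\,2^{n'/m}\,2^{-(\sigma-\varepsilon)(n'-n-2\varepsilon n')},$$
which gives the claim. ∎

*Proof of Theorem 1.* By Lemma 7, only the lower bounds for the Hausdorff dimensions remain. In each case we push forward Lebesgue measure on a subset of $E$ of positive measure, and apply the mass distribution principle.

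Suppose first that $\operatorname{tr}\Lambda<1$. Let $0<\varrho<1$, and let $P$ be a dyadic $n$-interval with $n\le\alpha^{-1}\log(1/\varrho)$. Put $n'=\lceil\alpha^{-1}\log(K/\varrho)\rceil$. The unit ball of $\|\cdot\|_{n'}$ lies in the Euclidean ball of radius $\varrho$. So the latter can be covered by $C\varrho^d2^{n'\operatorname{tr}\Lambda}$ translates of the former. Lemma 8 gives
$$\big|\{t\in G\cap P:|F(t)-y|\le\varrho\}\big|\le C_G\,2^{-n(1-\operatorname{tr}\Lambda)}\varrho^{\,d-C\varepsilon}. \tag{13}$$
Taking $n=0$ shows that $\dim_HF(E)\ge d-C\varepsilon$. Taking $2^{-n}\asymp\varrho$ shows that the graph has dimension at least $d+1-\operatorname{tr}\Lambda-C\varepsilon=s_0-C\varepsilon$.

Now suppose that $\operatorname{tr}\Lambda\ge1$, so that $a<1$ and $s_0\le d$. Let $F^{\le}$ and $F^{<}$ be the spectral projections of $F$ corresponding to the exponents $\alpha_i\le a$ and $\alpha_i<a$. They are curves of the type in Definition 1. The trace belonging to $F^{\le}$ is at least $1$, and the trace belonging to $F^<$ is less than $1$. Intersect $E$ with sets from Lemma 8 for both curves, obtaining a set $G$ of positive measure.

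Consider a ball of radius $\varrho=2^{-an}$. Its projection to the range of $F^\le$ can be covered by $2^{o(n)}$ unit balls of the norm of level $n$. Apply Lemma 8 to $F^{\le}$, with $\sigma=1$, between the levels $0$ and $n$. It shows that at most $C_G2^{5\varepsilon n}$ dyadic $n$-intervals contain a point of $G$ whose image lies in the ball.

On each of these intervals, apply (13) to $F^<$; the bound is trivial if its range is $\{0\}$. By (12), the points of $G$ mapped into the ball have measure at most
$$C_G\,\varrho^{-C\varepsilon}\,2^{-n}\prod_{\alpha_i<a}2^{-(a-\alpha_i)n}=C_G\,\varrho^{\,s_0-C\varepsilon}.$$
Hence $\dim_HF(E)\ge s_0-C\varepsilon$. The same bound holds for the graph, which projects onto the image. Let $\varepsilon\to0$. ∎

## 5. Curves and attractors with constant scaling

By the multiplicative Jordan decomposition, $A=b^{-\Lambda}A_e$. Here $\Lambda$ is real, it commutes with $A_e$, and the powers $A_e^j$, $j\in\mathbb Z$, are bounded. Both $\Lambda$ and $A_e$ preserve every $A$-invariant subspace.

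*Proof of Theorem 2.* (i) Group the positive frequencies of $\psi$ into classes modulo multiplication by powers of $b$. Collecting equal frequencies gives
$$\Psi(t)=\psi_0(t)+\sum_{\ell=1}^r\sum_{j\ge0}\operatorname{Re}\big(A^jv_\ell\,e^{i\xi_\ell b^jt}\big). \tag{14}$$
Here $\psi_0$ is a trigonometric polynomial, and the $\xi_\ell>0$ lie in distinct classes. The set of frequencies in (14) is lacunary. After rescaling $t$, we may assume that they are all at least $1$.

Let $U_0$ be the smallest $A$-invariant subspace containing the real and imaginary parts of the $v_\ell$. By the Cayley–Hamilton theorem, the real and imaginary parts of the vectors $A^jv_\ell$, $0\le j<d$, span $U_0$. The matrices $b^{j\Lambda}A^j=A_e^j$ and their inverses are bounded. Hence the double series is a $\Lambda|_{U_0}$-curve in $U_0$.

If a functional $e$ vanishes on $U_0$, then $e\circ\Psi$ is a trigonometric polynomial. Otherwise, (R1) and (R3) show that $e\circ\Psi$ has amplitude at least a constant times $\xi^{-\beta}$ at infinitely many frequencies $\xi$. An almost periodic Lipschitz function has amplitudes $O(1/\xi)$, so $e\circ\Psi$ is not Lipschitz. Thus $U=U_0$.

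Adding $\psi_0$ changes the graph by a bi-Lipschitz map, so Theorem 1 gives its dimension. If $U=\mathbb R^d$, then $\Psi$ itself is a $\Lambda$-curve up to an additive constant, and Theorem 1 also gives the dimension of the image.

(ii) Put $N=(M^{-1})^T$. Apart from finitely many terms and complex conjugation, the Fourier series of $\Psi$ consists of the terms $A^jv_\ell e^{2\pi i\langle N^jk_\ell,x\rangle}$, $j\ge0$. The nonzero vectors $k_1,\dots,k_r\in\mathbb Z^2$ lie in orbits which are distinct up to sign.

Let $e_s$ and $e_u$ be the stable and unstable directions of $M$. On a line $x+te_s$, these terms have the frequencies $2\pi|\langle k_\ell,e_s\rangle|b^j$. They are nonzero and distinct, because $e_s$ has irrational slope. So the restriction of $\Psi$ to this line has the form (14), up to unimodular factors and conjugation of coefficients. These changes do not affect the spanning condition.

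As in (i), $U$ is the invariant subspace generated by the $v_\ell$, and the graph over every stable segment has dimension $s_0(U)$. The covering estimate in Lemma 7 is uniform over these segments.

The function $\Psi$ is Lipschitz in the direction $e_u$. Taking $O(1/\varrho)$ stable segments at spacing $\varrho$, we see that the attractor has upper box-counting dimension at most $1+s_0(U)$. Finally, the slicing inequality [14, Theorem 7.7], applied to the unstable coordinate, shows that its Hausdorff dimension is at least $1+s_0(U)$. ∎
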